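\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{{\mathbb R}}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator*{\essinf}{ess\,inf}
\numberwithin{equation}{section}

\title[Partial regularity without growth conditions]{Boundedness and partial regularity without growth conditions for autonomous variational problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $F$ be any smooth function on $\R^N$ with positive definite Hessian. We prove that every locally bounded scalar local minimizer of $\int F(\nabla u)$ is smooth on an open set of full measure. No growth, doubling or symmetry condition is imposed on $F$. The result extends to coercive Lagrangians $H(u,\nabla u)$ of arbitrary growth in the gradient which are, for instance, convex, or polynomial in the state variable. We also show that, for every continuous coercive autonomous Lagrangian, all the minimizers with bounded boundary datum are bounded, with a sharp estimate. Together, these results give an analogue of Tonelli's partial regularity theorem for multiple integrals. The singular set can have full Hausdorff dimension.
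\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Statement of the problem}
Fix a bounded open set $\Omega\subset\R^N$, $N\geq2$, and a boundary datum $\varphi\in W^{1,1}(\Omega)\cap L^\infty(\Omega)$. To a continuous function $H:\R\times\R^N\to\R$ we associate the problem of minimizing
\[
\mathcal L(u):=\int_\Omega H(u,\nabla u)\,dx
\]
over
\[
\mathcal A:=\left\{u\in\varphi+W^{1,1}_0(\Omega):H(u,\nabla u)\in L^1(\Omega)\right\}.
\]
Bousquet, Mariconda and Treu \cite{BMT1,BMT2} have shown that bounded functions are dense in $\mathcal A$, in norm and in energy, whatever the growth of $H$. Their result is a step toward excluding the Lavrentiev phenomenon, that is, toward approximating minimizers by regular functions. We ask how regular the minimizers themselves are when the growth of $H$ is unrestricted.

For simple integrals, the answer is Tonelli's theorem (see \cite{BallMizel}): if the Lagrangian is smooth, with a positive second derivative in the gradient variable, then every minimizer is smooth outside a closed null set.

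\begin{definition}
Let $L:\Omega\times\R\times\R^N\to\R$ be a Borel function. A function $u\in W^{1,1}_{\rm loc}(\Omega)$ with $L(x,u,\nabla u)\in L^1_{\rm loc}(\Omega)$ is a \emph{local minimizer} for $L$ if
\[
\int_{[v\neq u]}L(x,u,\nabla u)\,dx\leq\int_{[v\neq u]}L(x,v,\nabla v)\,dx
\]
for every $v\in W^{1,1}_{\rm loc}(\Omega)$ such that $L(x,v,\nabla v)\in L^1_{\rm loc}(\Omega)$ and $v-u$ has compact support. The \emph{singular set} $\Sigma(u)$ is the complement in $\Omega$ of the largest open set on which $u$ has a $C^\infty$ representative.
\end{definition}

In its simplest form, our main result reads as follows.

\begin{theorem}\label{thm-F}
Let $F\in C^\infty(\R^N)$ be such that $\nabla^2F(\xi)$ is positive definite for every $\xi$. If $u$ is a locally bounded local minimizer for $F$, then the relatively closed set $\Sigma(u)$ has Lebesgue measure zero. If $F$ is analytic, then $u$ is analytic outside $\Sigma(u)$.
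\end{theorem}

Minimizers of such integrals can be singular, as shown by the unbounded examples of Giaquinta \cite{Giaquinta} and Marcellini \cite{Marcellini} and by the recent non-Lipschitz examples of De~Filippis \cite{DeFilippis}. The interior regularity theory therefore restricts the behavior of $F$ at infinity. Under $(p,q)$-growth and ellipticity conditions, Lipschitz regularity holds when $q/p$ is close enough to $1$ \cite{Marcellini,BellaSchaffner}. For bounded minimizers, it holds when $2\leq p\leq q<p+2$ \cite{AdimurthiTewary}, and for arbitrary gaps under special structures such as the orthotropic one \cite{BousquetBrasco}. The partial regularity theorems, which cover vector-valued maps as well, also assume standard growth \cite{AnzellottiGiaquinta} or a bound on the gap, see e.g.\ \cite{GmeinederKristensen}. The Hilbert--Haar theory needs no growth condition, but it requires a convex domain and special boundary data, see e.g.\ \cite{Clarke}. To our knowledge, the conclusion of Theorem~\ref{thm-F} is not available in this literature even for integrands of polynomial growth.

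To allow a dependence on the state variable, we use the following condition.

\begin{definition}\label{def-R}
A continuous function $G:\R\times\R^N\to[0,+\infty)$ satisfies \emph{condition} (R) if for every $M>0$ there is $C\geq1$ such that
\[
\sup_{t\in I}G(t,\xi)\leq C\Bigl(1+\sup_{t\in E}G(t,C\xi)\Bigr)
\]
for every $\xi\in\R^N$, every nondegenerate interval $I\subset[-M,M]$ and every measurable set $E\subset I$ with $|E|\geq|I|/4$.
\end{definition}

Condition (R) puts no restriction on the growth in $\xi$. It is stable under sums, and it holds in each of the following cases.
\begin{enumerate}
\item $G$ is convex in $(t,\xi)$. Indeed, $2G(t,\xi)\leq G(\tau,2\xi)+G(2t-\tau,0)$.
\item $G(t,\xi)=\sum_{i=0}^dt^iG_i(\xi)$, with arbitrary continuous coefficients $G_i$. This follows from the Remez inequality \cite[Section~5.1]{BorweinErdelyi}. An example is $|\xi|^2+(\xi_1+t\xi_2)^{2n}$, whose direction of fast growth turns with $t$.
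\item $|\partial_tG|\leq C(1+G)$, with $C$ locally bounded in $t$. This follows from Gronwall's lemma.
\end{enumerate}

For the Dirichlet problem, boundedness need not be assumed. It holds for every coercive $H$, with no convexity and no upper bound.

\begin{theorem}\label{thm-H}
Let $H$ be continuous and such that $H(t,\xi)\geq\Phi(|\xi|)$, where $\Phi$ is convex and strictly increasing on $[0,+\infty)$, with $\Phi(0)=0$. Let $u$ minimize $\mathcal L$ on $\mathcal A$.
\begin{enumerate}
\item[(i)] Set $m^-:=\essinf\varphi$ and $m^+:=\esssup\varphi$, and let $\rho$ be the radius of a ball of measure $|\Omega|$. Then, a.e.\ in $\Omega$,
\[
m^--\rho\,\Phi^{-1}\bigl(H(m^-,0)\bigr)\leq u\leq m^++\rho\,\Phi^{-1}\bigl(H(m^+,0)\bigr).
\]
\item[(ii)] If moreover $H$ is $C^\infty$, satisfies {\rm(R)}, and $\nabla^2_\xi H$ is everywhere positive definite, then $|\Sigma(u)|=0$.
\end{enumerate}
\end{theorem}

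Up to an additive constant, the coercivity assumption only means that $H\geq c|\xi|-C$ for some $c>0$. The bound in (i) is attained: take $H=\max(\Phi(|\xi|),\Phi(R))$, a ball $\Omega$, $\varphi=0$ and $u=R\operatorname{dist}(\cdot,\partial\Omega)$. Earlier global bounds, such as those in \cite{Talenti,Cianchi,CupiniMarcellini}, allow a dependence on $x$ but rely on growth conditions in the state variable. The conclusion of (ii) cannot be improved to a dimension estimate:

\begin{proposition}\label{prop-example}
For every $N\geq2$, there exist $\Omega$, $\varphi$, $H$ and $u$ satisfying all the assumptions of Theorem~\ref{thm-H}{\rm(ii)} and such that $\Sigma(u)$ has Hausdorff dimension $N$.
\end{proposition}

Theorem~\ref{thm-F} and Theorem~\ref{thm-H}(ii) follow from a local statement, in which the Lagrangian is only required to be comparable to an autonomous one.

\begin{theorem}\label{thm-L}
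Let $G:\R\times\R^N\to[0,+\infty)$ be continuous, convex in $\xi$, and satisfy {\rm(R)}. Assume that $G(t,\xi)\to+\infty$ as $|\xi|\to+\infty$, for every $t$. Let $L$ be a Borel function such that, on each compact subset of $\Omega\times\R$ and for some $C\geq1$ depending on this subset,
\begin{equation}\label{eq-comparable}
G(t,\xi/C)-C\leq L(x,t,\xi)\leq G(t,C\xi)+C\qquad\text{for every }\xi\in\R^N.
\end{equation}
Let $u$ be a locally bounded local minimizer for $L$.
\begin{enumerate}
\item[(i)] The function $u$ has a representative which is differentiable, in the classical sense, at almost every point.
\item[(ii)] If $L$ is $C^\infty$ and $\nabla^2_\xi L$ is everywhere positive definite, then $|\Sigma(u)|=0$. If $L$ is also analytic, then $u$ is analytic outside $\Sigma(u)$.
\end{enumerate}
\end{theorem}

We do not know whether (R) can be removed from these statements. It is void when $G$ does not depend on $t$.

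\subsection{Ideas of the proof}
As in \cite{BMT1,BMT2}, our competitors are truncations $\min(u,\psi)$ and $\max(u,\psi)$ by barriers $\psi$ whose gradients are adapted to the Lagrangian. We never multiply $u$ by a cut-off function, since the cost of doing so cannot be controlled without growth conditions.

\smallskip
{\bf Step 1} Let $\Gamma(t)$ be the value at $\xi=0$ of the convex envelope of $H(t,\cdot)$. Two ingredients of \cite{BMT2}, oscillating barriers and Jensen's inequality on level sets, show that the mean energy of a minimizer is at most $\Gamma(t)$ on $[u>t]$ and at least $\Gamma(t)$ on $[u=t]$. We observe that the mean energy on $[u>t]$ is then nonincreasing in $t$. This gives the $L^\infty$ bound.

\smallskip
{\bf Step 2} The main point is to exclude thin spikes near almost every point. Suppose that $L=F(\xi)$ is even, and let $K:=[F\leq s]$ with $s$ large. A cone whose gradient lies in $K$ has energy density at most $s$, while $F/s+1$ dominates the gauge of $K$. When $u$ is truncated by such a cone, the factor $s$ cancels. Hence, if Euclidean balls are replaced by dilates of the polar body of $K$, a lemma of De Giorgi type holds with constants \emph{independent of $s$}. The constants in Vitali's covering argument do not depend on the shape of the body either. It follows that $u$ is touched from above and from below by cones, outside a set whose measure tends to $0$ as $s\to+\infty$.

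When the Lagrangian depends on $t$, so does $K$, and the level sets of the cones become Minkowski integrals of the polar bodies. Condition (R) gives a doubling property for these sets.

\smallskip
{\bf Step 3} By Stepanov's theorem, $u$ is differentiable almost everywhere; for uniformly elliptic equations, this way of using a local bound goes back to Bojarski \cite{Bojarski}. Near a point of differentiability, $u$ is uniformly close to an affine function, and this implies smoothness. The latter principle is that of Savin's small perturbation theorem \cite{Savin}, see also \cite{DeSilvaSavin}. We give a variational proof, because $u$ is not known to be continuous.

\section{Proof of Theorem~\ref{thm-H}(i)}

We write $B_r(x)$ for open Euclidean balls, and $B_r:=B_r(0)$. The following lemma is classical.

\begin{lemma}\label{lm-sup}
Let $w\in W^{1,1}(\R^N)$ be nonnegative, with $|[w>0]|<+\infty$. Assume that, for some $R\geq0$,
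\[
\int_{[w>t]}|\nabla w|\,dx\leq R\,|[w>t]|\qquad\text{for every }t\geq0.
\]
Then $w\leq R\,\bigl(|[w>0]|/|B_1|\bigr)^{1/N}$ a.e.
\end{lemma}
\begin{proof}
Set $\mu(t):=|[w>t]|$ and $Z(t):=N|B_1|^{1/N}\int_t^{+\infty}\mu^{1-1/N}$. The coarea formula and the isoperimetric inequality give $Z\leq R\mu$. We may assume that $T:=\esssup w>0$. Then $R>0$ and, a.e.\ on $(0,T)$,
\[
-(Z^{1/N})'=|B_1|^{1/N}(\mu/Z)^{1-1/N}\geq|B_1|^{1/N}R^{1/N-1}.
\]
It remains to integrate on $(0,T)$ and to use $Z(0)\leq R\mu(0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-H}{\rm(i)}]
By symmetry, it is enough to prove the upper bound. Write $m:=m^+$ and assume that $T:=\esssup u\in(m,+\infty]$. If $\psi\geq m$ is Lipschitz, then $0\leq(u-\psi)^+\leq(u-\varphi)^+$. Hence $(u-\psi)^+\in W^{1,1}_0(\Omega)$ and $\min(u,\psi)\in\mathcal A$. Set
\[
\mu(t):=|[u>t]|,\qquad X(t):=\int_{[u>t]}H(u,\nabla u)\,dx,\qquad\Gamma(t):=\bigl(H(t,\cdot)\bigr)^{**}(0),
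\]
where $^{**}$ denotes the convex envelope.

We first claim that
\begin{equation}\label{eq-upper}
X(t)\leq\Gamma(t)\mu(t)\qquad\text{for every }t\geq m.
\end{equation}
Let $\varepsilon>0$. By the scalar relaxation theorem \cite[Chapter~X]{EkelandTemam}, there is a Lipschitz function $b$ on $[0,1]^N$, vanishing on the boundary, such that $\int_{[0,1]^N}H(t,\nabla b)\leq\Gamma(t)+\varepsilon$. Extend $b$ periodically, add a constant so that $b\geq0$, and set $\psi_k(x):=t+b(kx)/k$. Since $u$ is a minimizer and $H\geq0$,
\[
\int_{[u>\psi_k]}H(u,\nabla u)\,dx\leq\int_{[u>t]}H\bigl(\psi_k(x),\nabla b(kx)\bigr)\,dx.
\]
Letting $k\to+\infty$ and then $\varepsilon\to0$, we obtain \eqref{eq-upper}.

Next, let $\nu$ be the image under $u$ of the Lebesgue measure on $\Omega$. Disintegrate the image under $(u,\nabla u)$ as $d\pi_t(\xi)\,d\nu(t)$, with probability measures $\pi_t$. For $g\in C_c((m,+\infty))$, the field $g(u)\nabla u$ is the gradient of a function in $W^{1,1}_0(\Omega)$, so its integral vanishes. Thus $\pi_t$ has barycenter $0$ for $\nu$-a.e.\ $t>m$, and Jensen's inequality gives
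\begin{equation}\label{eq-lower}
e(t):=\int_{\R^N}H(t,\xi)\,d\pi_t(\xi)\geq\Gamma(t)\qquad\text{for $\nu$-a.e. }t>m.
\end{equation}

The mean energy $\mathcal M:=X/\mu$ is right-continuous and locally of bounded variation on $[m,T)$. We have $dX=-e\,d\nu$ and $d\mu=-d\nu$. The product rule $dX=\mathcal M(t)\,d\mu+\mu(t^-)\,d\mathcal M$, together with \eqref{eq-upper} and \eqref{eq-lower}, yields
\[
\mu(t^-)\,d\mathcal M=\bigl(\mathcal M(t)-e(t)\bigr)\,d\nu\leq0\qquad\text{on }(m,T).
\]
Therefore $\mathcal M(t)\leq\mathcal M(m)\leq H(m,0)$ on $[m,T)$. By Jensen's inequality for $\Phi$,
\[
\int_{[u>t]}|\nabla u|\,dx\leq\Phi^{-1}\bigl(H(m,0)\bigr)\,\mu(t)\qquad\text{for every }t\geq m.
\]
We conclude by applying Lemma~\ref{lm-sup} to $(u-m)^+$, extended by $0$.
\end{proof}

\section{Proof of Theorem~\ref{thm-L}(i)}

Fix a ball $B$ whose concentric double $2B$ has its closure in $\Omega$. Fix $m>0$ and a Borel representative of $u$ such that $|u|\leq m$ on $2B$, and set $M:=5m$. All the intervals in this section are compact subintervals of $[-M,M]$.

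Replacing $G$ by $\bigl(G-\max_{|t|\leq M}G(t,0)\bigr)^+$, we may assume that $G(t,0)=0$ for $|t|\leq M$. Then $G(t,\lambda\xi)$ is nondecreasing in $\lambda\geq0$. Hence (R) and \eqref{eq-comparable} hold for $x\in2B$ and $|t|\leq M$ with a common constant $C_0\geq1$.

The construction depends on a parameter $s\geq C_0$, which will tend to $+\infty$. \emph{The constants $C$, $C_1$, $D$, $\Lambda$, $\Lambda'$ and $\varepsilon_0$ below depend only on $N$ and $C_0$, and not on $s$.}

\subsection{A family of convex bodies}
For $|t|\leq M$, the set $K_t:=\{\xi:G(t,\xi)\leq s\}$ is a compact convex neighborhood of $0$. Let $\gamma_t$ be its gauge. For $a>0$, the numbers $\gamma_t(\xi)-a$ and $G(t,\xi/a)-s$ have the same sign, so $\gamma_t(\xi)$ is continuous in $(t,\xi)$. By convexity,
\begin{equation}\label{eq-gauge}
G(t,\xi)\geq s\bigl(\gamma_t(\xi)-1\bigr).
\end{equation}
We introduce the norms
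\[
h_t(\xi):=C_0\max\bigl(\gamma_t(\xi),\gamma_t(-\xi)\bigr).
\]
There are $\alpha=\alpha(s)>0$ and $\omega=\omega(s)$ such that, for $|t|\leq M$,
\begin{equation}\label{eq-omega}
\alpha|\xi|\leq h_t(\xi)\leq\omega|\xi|,\qquad\lim_{s\to+\infty}\omega(s)=0.
\end{equation}
The last property holds because $G$ is bounded on compact sets. We have no control on $\omega/\alpha$.

For $I=[a,b]$, let $W(I)=W(a,b)$ be the compact symmetric convex set whose support function is $\xi\mapsto\int_Ih_t(\xi)\,dt$. Then
\begin{equation}\label{eq-additive}
W(a,b)+W(b,c)=W(a,c),\qquad\overline B_{\alpha|I|}\subset W(I)\subset\overline B_{\omega|I|}.
\end{equation}
The next lemma is the only place where (R) is used.

\begin{lemma}\label{lm-doubling}
Let $D:=12C_0^2$. If $J\subset I$ and $\theta:=|J|/|I|>0$, then
\[
D^{-1}\theta^D\,W(I)\subset W(J)\subset D\theta\,W(I).
\]
\end{lemma}
\begin{proof}
Assume first that $\theta\geq1/2$. Let $\xi\neq0$ and $a:=2|J|^{-1}\int_J\gamma_t(\xi)\,dt$. The set $E:=\{t\in J:\gamma_t(\xi)\leq a\}$ has measure at least $|I|/4$, and $G(t,\xi/a)\leq s$ on $E$. By (R), $G(t,\xi/(C_0a))\leq2C_0s$ for every $t\in I$. By \eqref{eq-gauge}, $\gamma_t(\xi)\leq3C_0^2a$ on $I$. Applying this to $\xi$ and to $-\xi$, we get
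\begin{equation}\label{eq-reverse}
\sup_{t\in I}h_t(\xi)\leq\frac{D}{2|J|}\int_Jh_t(\xi)\,dt\qquad\text{whenever }|J|\geq|I|/2.
\end{equation}
The case $J=I$ of \eqref{eq-reverse} implies the second inclusion of the lemma, for every $\theta$. Moreover, \eqref{eq-reverse} gives $W(I)\subset DW(J)$ when $\theta\geq1/2$. Iterating at most $1+\log_2(1/\theta)$ times, and using $\log_2D\leq D$, we obtain the first inclusion.
\end{proof}

\subsection{The barriers}
In this section, the minimality of $u$ is used only through the following inequality.

\begin{lemma}\label{lm-barrier}
Let $U\subset2B$ be open, and let $\psi:U\to[-M,M]$ be a Lipschitz function such that $h_\psi(\nabla\psi)\leq1$ a.e. Assume that $A:=U\cap[u>\psi]$ is contained, up to a null set, in a compact subset of $U$. Then
\[
\int_Ah_u(\nabla u)\,dx\leq C_1|A|,\qquad\text{where }C_1:=(N+1)C_0(4C_0+1).
\]
\end{lemma}
\begin{proof}
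Let $v:=\min(u,\psi)$ in $U$ and $v:=u$ elsewhere. By \eqref{eq-comparable} and \eqref{eq-gauge},
\[
L(x,\psi,\nabla\psi)\leq2s,\qquad L(x,u,\nabla u)\geq s\bigl(\gamma_u(\nabla u)/C_0-2\bigr).
\]
Comparing $u$ with $v$ and dividing by $s$, we obtain
\begin{equation}\label{eq-onesided}
\int_A\gamma_u(\nabla u)\,dx\leq4C_0|A|.
\end{equation}

It remains to deal with the lack of symmetry of $\gamma_t$. This gauge is the support function of the polar body $K_t^\circ$. Let $c(t)$ be the centroid of $K_t^\circ$, which depends continuously on $t$. Minkowski's inclusion $c(t)-K_t^\circ\subset N(K_t^\circ-c(t))$, see \cite[No.~34]{BonnesenFenchel}, reads
\[
\gamma_t(-\xi)+\langle c(t),\xi\rangle\leq N\bigl(\gamma_t(\xi)-\langle c(t),\xi\rangle\bigr).
\]
Consequently,
\begin{equation}\label{eq-centroid}
h_t(\xi)\leq(N+1)C_0\bigl(\gamma_t(\xi)-\langle c(t),\xi\rangle\bigr).
\end{equation}
If $\mathbf c$ is a primitive of $c$, the field $\mathbf c(u)-\mathbf c(v)$ has compact support in $U$, so its divergence has integral $0$. Since $c(t)\in K_t^\circ$, it follows that
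\[
-\int_A\langle c(u),\nabla u\rangle\,dx=-\int_A\langle c(\psi),\nabla\psi\rangle\,dx\leq\int_A\gamma_\psi(-\nabla\psi)\,dx\leq|A|.
\]
Together with \eqref{eq-onesided} and \eqref{eq-centroid}, this proves the lemma.
\end{proof}

Given $z\in\R^N$ and $-M\leq a<T\leq M$, we define the truncated cone
\begin{equation}\label{eq-cone}
\psi_a(x):=\min\bigl(\{\tau\in[a,T]:x-z\in W(a,\tau)\}\cup\{T\}\bigr).
\end{equation}
It is nondecreasing in $a$. By \eqref{eq-additive}, if $\psi_a(x)=\tau<\tau+\varepsilon\leq T$, then
\[
\psi_a(x+k)\leq\psi_a(x)+\varepsilon\qquad\text{for every }k\in W(\tau,\tau+\varepsilon).
\]
In particular, $\psi_a$ is $(1/\alpha)$-Lipschitz. As $\varepsilon\to0$, the sets $\varepsilon^{-1}W(\tau,\tau+\varepsilon)$ converge in the Hausdorff distance to the body with support function $h_\tau$. Hence $h_{\psi_a}(\nabla\psi_a)\leq1$ at every point of differentiability in $[\psi_a<T]$. On $[\psi_a=T]$, the gradient vanishes a.e. Thus $\psi_a$ can be used in Lemma~\ref{lm-barrier}.

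\subsection{A lemma of De Giorgi type}
The following estimate replaces both the Sobolev and the Poincar\'e inequalities. It does not use minimality.

\begin{lemma}\label{lm-translation}
Let $J=[a,b]$ with $a<b$, let $\lambda>0$ and $k\in\lambda W(J)$. Let $S\subset[u\geq b]$ be measurable, and let $U\subset2B$ be a compact set containing $S+\lambda W(J)$. Then
\[
|\{x\in S:u(x+k)\leq a\}|\leq\lambda\int_{U\cap[a<u<b]}h_u(\nabla u)\,dx.
\]
\end{lemma}
\begin{proof}
Let $n\geq1$, $\delta:=(b-a)/n$ and $J_i:=[b-i\delta,b-(i-1)\delta]$ for $1\leq i\leq n$. By \eqref{eq-additive}, $k=k_1+\dots+k_n$ with $k_i\in\lambda W(J_i)$. For $x\in S$, set $x_0:=x$ and $x_i:=x_{i-1}+k_i$. The segments $[x_{i-1},x_i]$ lie in $U$. Let $T_i$ be the continuous function which is affine on $J_i$, equal to $0$ on its left and to $1$ on its right. We have $T_i\leq T_{i+1}$ and $T_1(u(x_0))=1$. If $u(x+k)\leq a$, then $T_n(u(x_n))=0$, and therefore
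\[
1\leq\sum_{i=1}^n\bigl(T_i(u(x_{i-1}))-T_i(u(x_i))\bigr).
\]
Integrating $\nabla(T_i\circ u)$ along the segments, we see that the measure to be estimated is at most
\[
\sum_{i=1}^n\frac1\delta\int_{U\cap[u\in\mathring J_i]}|\langle k_i,\nabla u\rangle|\,dx
\leq\lambda\sum_{i=1}^n\int_{U\cap[u\in\mathring J_i]}\Bigl(\frac1\delta\int_{J_i}h_t(\nabla u)\,dt\Bigr)dx.
\]
We let $n\to+\infty$ and use dominated convergence.
\end{proof}

\begin{lemma}\label{lm-DeGiorgi}
There is $\varepsilon_0\in(0,1/2]$ with the following property. Let $W:=W(t,t+r)$ with $r>0$, and let $U:=z+2W\subset2B$. Assume that
\[
u\leq t+r\ \text{ a.e.\ in }U,\qquad|U\cap[u>t+r/4]|\leq\varepsilon_0|W|.
\]
Then $u\leq t+r/2$ a.e.\ in a neighborhood of $z$.
\end{lemma}
\begin{proof}
We use the cones \eqref{eq-cone} with $T:=t+r$. For $t\leq a<T$, set
\[
A(a):=U\cap[\psi_a<u\leq T],\qquad V(a):=|A(a)|/|W|.
\]
Up to a null set, $A(a)$ is equal to $U\cap[u>\psi_a]$. Since $A(a)\subset z+W$, Lemma~\ref{lm-barrier} gives
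\begin{equation}\label{eq-energy}
\int_{A(a)}h_u(\nabla u)\,dx\leq C_1|A(a)|.
\end{equation}
We claim that, for $t\leq a<a'<T$ and $\theta:=(a'-a)/r$,
\begin{equation}\label{eq-iteration}
V(a')\leq C\theta^{-D^2}V(a)^{1+1/N}.
\end{equation}
Set
\[
\delta:=\frac{r\theta^D}{3D^2}<a'-a,\qquad\lambda:=D\Bigl(\frac r\delta\Bigr)^D\bigl(2V(a)\bigr)^{1/N}.
\]
It is enough to prove that $V(a')\leq2C_1\lambda V(a)$. Since $V(a')\leq V(a)$, we may assume that $0<\lambda\leq1$.

For the integers $j\geq0$ such that $b_j:=a'+j\delta<T$, let
\[
S_j:=A(a')\cap[b_j\leq\psi_{a'}<b_j+\delta],\qquad J_j:=[b_j-\delta,b_j],
\]
and $U_j:=z+W(a,b_j-\delta)$. The sets $S_j$ form a partition of $A(a')$, and $u>b_j$ on $S_j$. By Lemma~\ref{lm-doubling}, every interval $J\subset[t,T]$ of length at most $\delta$ satisfies
\[
W(J)\subset\frac{D\delta}{r}W\subset\frac13W(a,a').
\]
We use this for $[b_j,\min(b_j+\delta,T)]$, and twice for $J_j$, to get
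\[
S_j+\lambda W(J_j)\subset z+W(a',b_j)+\frac23W(a,a')\subset U_j.
\]
The last inclusion is checked on the support functions.

On $U_j$, we have $\psi_a\leq b_j-\delta$. Hence $U_j\cap[u>b_j-\delta]\subset A(a)$, up to a null set. On the other hand, Lemma~\ref{lm-doubling} and the choice of $\lambda$ give $|\lambda W(J_j)|\geq2|A(a)|$. Thus, for every $x\in S_j$, the inequality $u(x+k)\leq b_j-\delta$ holds for at least half of the vectors $k\in\lambda W(J_j)$, in the sense of measure. By Fubini's theorem, there is one such $k$ for which it holds on at least half of $S_j$. Lemma~\ref{lm-translation} then implies that
\[
|S_j|\leq2\lambda\int_{A(a)\cap[b_j-\delta<u<b_j]}h_u(\nabla u)\,dx.
\]
Summing over $j$ and using \eqref{eq-energy}, we obtain $V(a')\leq2C_1\lambda V(a)$. This proves \eqref{eq-iteration}.

Now let $a_n:=t+3r/8-2^{-n}r/8$. Then $V(a_0)\leq\varepsilon_0$ and
\[
V(a_{n+1})\leq C2^{nD^2}V(a_n)^{1+1/N}.
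\]
If $\varepsilon_0$ is small enough, then $V(a_n)\to0$, see \cite[Lemma~7.1]{Giusti}. Therefore $u\leq\psi_{t+3r/8}$ a.e.\ in $U$. This cone is continuous and takes the value $t+3r/8$ at $z$, which completes the proof.
\end{proof}

\subsection{The covering argument}
\begin{proof}[Proof of Theorem~\ref{thm-L}{\rm(i)}]
Let $\mathcal E$ be the set of those $x\in B$ for which there is no constant $c$ such that $u(y)\leq u(x)+c|y-x|$ for a.e.\ $y$ near $x$. This set does not depend on $s$. We shall prove that its outer measure satisfies, for every large $s$,
\begin{equation}\label{eq-weak}
|\mathcal E|\leq C\,\omega(s)\int_{2B}|\nabla u|\,dx.
\end{equation}

Set
\[
\Lambda:=2^{D+1}D,\qquad\lambda:=2\cdot8^DD\Lambda,\qquad\Lambda':=\Lambda+\lambda,
\]
and take $s$ so large that $2m\Lambda'\omega$ is smaller than the radius of $B$. We call \emph{dyadic} the numbers $r=2^{1-j}m$, $j\geq0$. For $x\in B$ and $r$ dyadic, let
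\[
I_r(x):=[u(x),u(x)+r],\qquad W_r(x):=W(I_r(x)),\qquad Q_r(x):=x+\Lambda W_r(x).
\]
Then $x+\Lambda'W_r(x)\subset2B$. We omit $x$ from the notation when it is fixed. Lemma~\ref{lm-doubling}, applied to the two halves of $I_r$, gives
\begin{equation}\label{eq-room}
2W_r\subset\Lambda W_{r/2},\qquad Q_{r/2}+2W_r\subset Q_r.
\end{equation}
Consider the density condition
\begin{equation}\label{eq-density}
|Q_r\cap[u>u(x)+r/4]|\leq\varepsilon_0|W_r|.
\end{equation}

\smallskip
\emph{If \eqref{eq-density} holds for every dyadic $r$, then $x\notin\mathcal E$.} Indeed, we have
\begin{equation}\label{eq-induction}
u\leq u(x)+r\quad\text{a.e.\ in }Q_r
\end{equation}
for $r=2m$. If \eqref{eq-induction} holds for $r$, then by \eqref{eq-room} we can apply Lemma~\ref{lm-DeGiorgi} with $t=u(x)$ at every $z\in Q_{r/2}$. This gives \eqref{eq-induction} for $r/2$, and hence for every dyadic $r$. Since $Q_r\supset B_{\alpha r}(x)$, we get $u(y)\leq u(x)+2|y-x|/\alpha$ for a.e.\ $y$ near $x$.

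\smallskip
\emph{At most points, \eqref{eq-density} holds for small $r$.} Let $B'$ be the set of those $x\in B$ at which $u$ is approximately differentiable and $8\Lambda\omega|\nabla u(x)|\leq1$. Sobolev functions are approximately differentiable a.e.\ \cite[Section~6.1]{EvansGariepy}, so
\begin{equation}\label{eq-Chebyshev}
|B\setminus B'|\leq8\Lambda\omega\int_B|\nabla u|\,dx.
\end{equation}
For $x\in B'$ and $y\in Q_r$, we have $|y-x|\leq\Lambda\omega r$, and thus $\langle\nabla u(x),y-x\rangle\leq r/8$. By approximate differentiability, the left-hand side of \eqref{eq-density} is $o(r^N)$ as $r\to0$, with $s$ fixed. Since $|W_r|\geq|B_1|(\alpha r)^N$, condition \eqref{eq-density} holds for every small $r$.

\smallskip
\emph{Each point of $\mathcal E\cap B'$ carries a definite amount of energy.} Let $x\in\mathcal E\cap B'$. By the two previous observations, there is a smallest dyadic $r=r(x)$ for which \eqref{eq-density} fails. Set
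\[
S:=Q_r\cap[u>u(x)+r/4],\qquad S':=Q_{r/2}\cap[u\leq u(x)+r/8].
\]
Then $|S|>\varepsilon_0|W_r|$. Since \eqref{eq-density} holds for $r/2$, we also have $|S'|\geq|Q_{r/2}|/2\geq|W_r|$, by \eqref{eq-room}. Moreover,
\[
\int_{2\Lambda W_r}|\{y\in S:y+k\in S'\}|\,dk=|S|\,|S'|.
\]
So the integrand is at least $\varepsilon_0(2\Lambda)^{-N}|W_r|$ for some $k\in2\Lambda W_r$. By Lemma~\ref{lm-doubling}, $k\in\lambda W(J)$ with $J:=[u(x)+r/8,u(x)+r/4]$. Lemma~\ref{lm-translation} now gives
\begin{equation}\label{eq-box}
|W_r(x)|\leq C\int_{\{y\,:\,(y,u(y))\in\mathcal R_x\}}h_u(\nabla u)\,dy,
\end{equation}
where
\[
\mathcal R_x:=\bigl(x+\Lambda'W_r(x)\bigr)\times I_r(x)\subset\R^{N+1}.
\]

\smallskip
\emph{Selection of disjoint boxes.} Go through the dyadic numbers $r$ in decreasing order. At each stage, select a maximal family of boxes $\mathcal R_x$ with $r(x)=r$ which are pairwise disjoint and disjoint from those already selected. The resulting family is countable. Every $\mathcal R_x$ meets a selected box $\mathcal R_{x'}$ with $r':=r(x')\geq r:=r(x)$. In that case,
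\[
I_r(x)\subset[u(x')-r',u(x')+2r']\subset[-M,M].
\]
By Lemma~\ref{lm-doubling}, $W_r(x)\subset3^DD\,W_{r'}(x')$, and therefore
\[
x\in x'+\Lambda'(1+3^DD)\,W_{r'}(x').
\]
Summing \eqref{eq-box} over the selected boxes, we find that
\[
|\mathcal E\cap B'|\leq C\int_{2B}h_u(\nabla u)\,dx\leq C\omega\int_{2B}|\nabla u|\,dx.
\]
Together with \eqref{eq-Chebyshev}, this proves \eqref{eq-weak}.

\smallskip
\emph{Conclusion.} Letting $s\to+\infty$ in \eqref{eq-weak}, we get $|\mathcal E|=0$. The same argument applies to $-u$, with $L(x,-t,-\xi)$ and $G(-t,-\xi)$. Let $\tilde u(y)$ be the upper limit, as $\rho\to0$, of the mean values of $u$ on $B_\rho(y)$. Then $\tilde u=u$ a.e., and the two one-sided estimates imply that
\[
\limsup_{y\to x}\frac{|\tilde u(y)-\tilde u(x)|}{|y-x|}<+\infty\qquad\text{for a.e.\ }x\in B.
\]
By Stepanov's theorem \cite[3.1.9]{Federer}, $\tilde u$ is differentiable a.e.\ in $B$. Countably many such balls cover $\Omega$.
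\end{proof}

\section{Proof of the partial regularity statements}

In this section, $L$ is $C^\infty$, $\nabla^2_\xi L$ is everywhere positive definite, and $u$ is a local minimizer for $L$. The next lemma uses no other assumption.

\begin{lemma}\label{lm-flat}
Let $\mathcal K\subset\Omega\times\R\times\R^N$ be compact. There are $\eta\in(0,1/4]$ and $C_2,\delta_0>0$ with the following property. Let $0<\delta\leq\delta_0$ and $0<r\leq\delta^3$. Let $z\in\Omega$, and let $\ell$ be an affine function such that
\[
(z,\ell(z),\nabla\ell)\in\mathcal K,\qquad\|u-\ell\|_{L^\infty(B_r(z))}\leq\delta r.
\]
Then there is an affine function $\ell'$ such that
\[
\|u-\ell'\|_{L^\infty(B_{\eta r}(z))}\leq\eta^{4/3}\delta r,\quad|\ell'(z)-\ell(z)|\leq\delta r,\quad|\nabla\ell'-\nabla\ell|\leq C_2\delta.
\]
\end{lemma}
\begin{proof}
There is $C_2$ such that, for every matrix $\mathsf A\in\nabla^2_\xi L(\mathcal K)$, every solution of $\operatorname{div}(\mathsf A\nabla v)=0$ in $B_1$ with $|v|\leq1$ satisfies
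\[
|\nabla v(0)|\leq C_2,\qquad|v(y)-v(0)-\langle\nabla v(0),y\rangle|\leq C_2|y|^2\quad\text{on }B_{1/4}.
\]
Fix $\eta\in(0,1/4]$ such that $2C_2\eta^2\leq\eta^{4/3}$. Assume by contradiction that the conclusion fails along a sequence $(\delta_j,r_j,z_j,\ell_j)$ with $\delta_j\to0$. We may assume that $P_j:=(z_j,\ell_j(z_j),\nabla\ell_j)$ converges to some $P$. Set $\mathsf A:=\nabla^2_\xi L(P)$ and $q(\zeta):=\frac12\langle\mathsf A\zeta,\zeta\rangle$.

The function $v_j(y):=(u-\ell_j)(z_j+r_jy)/(\delta_jr_j)$ satisfies $|v_j|\leq1$ in $B_1$. It is a local minimizer there for
\begin{multline*}
L_j(y,w,\zeta):=\delta_j^{-2}\Bigl(L\bigl(z_j+r_jy,\ \ell_j(z_j+r_jy)+\delta_jr_jw,\ \nabla\ell_j+\delta_j\zeta\bigr)\\
-L(P_j)-\delta_j\langle\nabla_\xi L(P_j),\zeta\rangle\Bigr).
\end{multline*}
Since $r_j\leq\delta_j^3$, we have $L_j\to q$ and $\nabla_\zeta L_j\to\nabla q$ uniformly on bounded sets. By convexity in $\zeta$, for every $R>0$ there is a sequence $\varepsilon_j\to0$ such that
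\begin{equation}\label{eq-tangent}
L_j(y,w,\zeta)\geq\langle\mathsf Ag,\zeta\rangle-q(g)-\varepsilon_j(1+|\zeta|)
\end{equation}
for $y\in B_1$, $|w|\leq R$, $|g|\leq R$ and \emph{every} $\zeta\in\R^N$. Taking $g=\zeta/|\zeta|$, we obtain $L_j\geq c|\zeta|-c^{-1}$ for $|w|\leq1$ and $j$ large, with $c>0$ independent of $j$.

\smallskip
\emph{Compactness.} Let $\psi$ be a Lipschitz function on $B_1$ such that $\psi\geq1$ near $\partial B_1$. Comparing $v_j$ with $\min(v_j,\psi)$, we get
\begin{equation}\label{eq-comparison}
\int_{[v_j>\psi]}L_j(y,v_j,\nabla v_j)\,dy\leq\int_{[v_j>\psi]}L_j(y,\psi,\nabla\psi)\,dy.
\end{equation}
The same holds for $\psi+a$, $a\geq0$. Hence there is $C_\psi$ such that, for $j$ large and every $a\geq0$,
\begin{equation}\label{eq-W11}
\int_{[v_j-\psi>a]}|\nabla(v_j-\psi)|\,dy\leq C_\psi\,|[v_j-\psi>a]|.
\end{equation}
Choosing $\psi<-1$ on a given compact subset of $B_1$, we see that $(v_j)$ is bounded in $W^{1,1}_{\rm loc}(B_1)$. Up to a subsequence, $v_j\to v$ in $L^1(B_1)$, with $|v|\leq1$.

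\smallskip
\emph{The limit equation.} For $\psi$ as above, the functions $w_j:=\max(v_j,\psi)$ are bounded in $W^{1,1}(B_1)$ by \eqref{eq-W11}. By \eqref{eq-comparison},
\[
\limsup_{j\to+\infty}\int_{B_1}L_j(y,w_j,\nabla w_j)\,dy\leq\int_{B_1}q(\nabla\psi)\,dy.
\]
We use \eqref{eq-tangent} with a field $g\in C^\infty_c(B_1;\R^N)$, integrate by parts and pass to the limit:
\[
-\int_{B_1}\max(v,\psi)\operatorname{div}(\mathsf Ag)\,dy-\int_{B_1}q(g)\,dy\leq\int_{B_1}q(\nabla\psi)\,dy.
\]
Taking the supremum over $g$, we deduce that $\max(v,\psi)\in W^{1,2}(B_1)$ and
\begin{equation}\label{eq-limit}
\int_{B_1}q\bigl(\nabla\max(v,\psi)\bigr)\,dy\leq\int_{B_1}q(\nabla\psi)\,dy.
\end{equation}
In particular, $v\in W^{1,2}_{\rm loc}(B_1)$. By mollification and lower semicontinuity, \eqref{eq-limit} extends to every $\psi\in W^{1,2}(B_1)$ which is equal to $1$ near $\partial B_1$.

Let $0\leq\phi\in C_c^\infty(B_1)$, and let $\chi\in C_c^\infty(B_1;[0,1])$ be equal to $1$ near the support of $\phi$. For $\psi:=\chi v+1-\chi-\varepsilon\phi$, we have $\max(v,\psi)=\psi+\varepsilon\phi$. Dividing \eqref{eq-limit} by $\varepsilon$ and letting $\varepsilon\to0^+$, we find that $\int\langle\mathsf A\nabla v,\nabla\phi\rangle\leq0$. The same argument applied to $-v_j$ gives the opposite inequality. Thus $\operatorname{div}(\mathsf A\nabla v)=0$, and $v$ is smooth.

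\smallskip
\emph{Uniform convergence.} Let $\varepsilon>0$, take $\chi\in C_c^\infty(B_1;[0,1])$ equal to $1$ on $B_{1/2}$, and set $\psi:=\chi v+1-\chi+\varepsilon$. Since $\psi\geq v+\varepsilon$, we have $|[v_j>\psi]|\to0$. By \eqref{eq-W11} and Lemma~\ref{lm-sup}, $\|(v_j-\psi)^+\|_{L^\infty(B_1)}\to0$. Arguing in the same way from below, we conclude that $v_j\to v$ in $L^\infty(B_{1/2})$. For $j$ large, the function
\[
\ell_j'(x):=\ell_j(x)+\delta_jr_jv(0)+\delta_j\langle\nabla v(0),x-z_j\rangle
\]
therefore has all the required properties. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-L}{\rm(ii)}]
By (i), it suffices to prove that $u$ is smooth near every point $x_0$ at which it is differentiable. Let $\ell_0$ be the affine function tangent to $u$ at $x_0$. We apply Lemma~\ref{lm-flat} with a compact neighborhood $\mathcal K$ of $(x_0,\ell_0(x_0),\nabla\ell_0)$. Fix a small $\delta\leq\delta_0$, and then $r\leq\delta^3$ such that $|u-\ell_0|\leq\delta r$ on $B_{2r}(x_0)$.

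Let $z\in B_r(x_0)$. The numbers $r_n:=\eta^nr$ and $\delta_n':=\eta^{n/3}\delta$ satisfy $r_n\leq(\delta_n')^3$. By induction, Lemma~\ref{lm-flat} provides affine functions $\ell_n$ such that
\[
\|u-\ell_n\|_{L^\infty(B_{r_n}(z))}\leq\delta_n'r_n.
\]
Indeed, the increments of $(\ell_n(z),\nabla\ell_n)$ are bounded by a geometric series whose sum is $O(\delta)$, so the points $(z,\ell_n(z),\nabla\ell_n)$ remain in $\mathcal K$ if $\delta$ is small. The sequence $(\ell_n)$ converges to an affine function $\ell^z$, and
\[
\|u-\ell^z\|_{L^\infty(B_\rho(z))}\leq C\rho^{4/3}\qquad\text{for }0<\rho\leq r,
\]
with $C$ independent of $z$. By Campanato's criterion, $u$ is $C^{1,1/3}$ near $x_0$. It thus solves the Euler--Lagrange equation weakly there. By the classical theory \cite{Morrey}, a $C^{1,1/3}$ solution of the Euler--Lagrange equation of a smooth (resp.\ analytic) Lagrangian with $\nabla_\xi^2L>0$ is smooth (resp.\ analytic).
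\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-F}]
The function $G(\xi):=F(\xi)-F(0)-\langle\nabla F(0),\xi\rangle$ has the same local minimizers as $F$. It is convex, vanishes at $0$ and is positive elsewhere, so it tends to $+\infty$ at infinity. Theorem~\ref{thm-L} applies with $L=G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-H}{\rm(ii)}]
By (i), $u$ is a bounded local minimizer. Theorem~\ref{thm-L} applies with $L=G=H$.
\end{proof}

\section{Proof of Proposition~\ref{prop-example}}

\begin{proof}
The example depends on one variable and is built from the Du Bois-Reymond first integral. Let $Y\subset(0,1)$ be a compact null set of Hausdorff dimension $1$. Let $g\in C^\infty(\R;[0,1])$ vanish exactly on $Y$. Since $|Y|=0$, there are $\varepsilon_n>0$ such that $|(0,1)\cap[g\leq\varepsilon_n]|\leq e^{-n}$ for $n\geq1$. Choose a smooth, even and positive function $f$ on $\R$ such that
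\[
\beta(v):=\int_v^{+\infty}\tau f(\tau)\,d\tau
\]
satisfies $\beta(0)>1$ and $\beta(n)\leq\varepsilon_n$ for every $n\geq1$. Define $F$ by $F''=f$ and $F(0)=F'(0)=0$. Then $F'$ is bounded and $vF'(v)-F(v)=\beta(0)-\beta(v)$ for $v\geq0$. Set
\[
H(t,\xi):=F(\xi_1)+\xi_2^2+\dots+\xi_N^2-g(t)+\kappa.
\]
For $\kappa$ large, $H\geq c|\xi|$ with $c>0$, and $H$ satisfies the assumptions of Theorem~\ref{thm-H}(ii).

The function $v:=\beta^{-1}\circ g:\R\to(0,+\infty]$ is continuous, bounded away from $0$, and infinite exactly on $Y$. Since $|(0,1)\cap[v\geq n]|\leq e^{-n}$, it belongs to $L^p(0,1)$ for every finite $p$. The map $t\mapsto\int_0^t1/v$ is a $C^1$ homeomorphism from $[0,1]$ onto some interval $[0,l]$, with an a.e.\ positive derivative. Its inverse $w$ is therefore absolutely continuous, with $w'=v\circ w$ a.e.\ and
\[
\int_0^l(w')^p\,dx_1=\int_0^1v^{p-1}\,dt<+\infty\qquad\text{for every }p\geq1.
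\]
So $w$ is H\"older continuous with every exponent less than $1$. It follows that $Z:=w^{-1}(Y)$ has Hausdorff dimension $1$.

Let $\Omega:=(0,l)\times(0,1)^{N-1}$ and $u(x):=\varphi(x):=w(x_1)$. The function $\sigma:=F'\circ v$ is bounded and continuous on $\R$. By convexity of $F$,
\[
H(t,\xi)\geq\sigma(t)\xi_1-\beta(0)+\kappa,
\]
with equality a.e.\ along $(u,\nabla u)$. The integral $\int_\Omega\sigma(\tilde u)\partial_1\tilde u\,dx$ has the same value for all $\tilde u\in\mathcal A$. Hence $u$ minimizes $\mathcal L$ on $\mathcal A$. Finally, $w'$ is essentially unbounded near every point of $Z$. Thus $\Sigma(u)$ contains $Z\times(0,1)^{N-1}$, which has Hausdorff dimension $N$.
\end{proof}

\section*{Declaration on the use of generative artificial intelligence}
This paper, including its proofs, was written by an AI system. It has not been refereed.

\end{document}
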